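\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lc}[1]{\langle #1\rangle}
\newcommand{\ls}[1]{[\![#1]\!]}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Infinite order of pseudo-Anosov classes in TQFT via Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\phi$ be any mapping class of a closed surface of genus at least $2$ having a pseudo-Anosov piece. We show that at almost every odd level, its image in the $SO(3)$ quantum representation has either trace zero or infinite order. Moreover, every arithmetic progression of odd levels contains a progression along which this image almost always has an exponentially large eigenvalue, for a suitable root of unity. In particular, the conjecture of Andersen, Masbaum and Ueno holds for $\phi$ on a set of levels of positive density.
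\end{abstract}

\section{Introduction}

The skein theory of \cite{BHMV} attaches to a closed oriented surface $\Sigma$ of genus $g\ge2$ a sequence of finite dimensional projective representations $\rho_N$ of its mapping class group $\Gamma_g$. March\'e and Narimannejad \cite{MN} proved that, for roots of unity tending to $-1$, the associated representations on endomorphisms converge to the action of $\Gamma_g$ on multicurves. They asked whether the Nielsen--Thurston classification can be seen in quantum representations, and what happens at other roots of unity. In this article we use the second question to attack the first.

The expected answer is the conjecture of Andersen, Masbaum and Ueno \cite{AMU}. Say that $\phi\in\Gamma_g$ has a \emph{pseudo-Anosov piece} if some power of it restricts to a pseudo-Anosov class on an essential subsurface, possibly $\Sigma$ itself. The conjecture predicts that $\rho_N(\phi)$ then has infinite order for all large $N$.

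It is known for the four-holed sphere \cite{AMU}, for the one-holed torus \cite{San}, and for several families on surfaces with boundary \cite{EJ,MS,DK}. Detcherry and Kalfagianni \cite{DK} showed that it follows from the volume conjecture of Chen and Yang \cite{CY}; see \cite{Shen,MWYY} for recent cases of the latter. For closed surfaces, the first pseudo-Anosov examples were found by Detcherry \cite{Det}, who treats the derived subgroup of the Johnson kernel at prime levels. A different criterion for the Nielsen--Thurston type, which does not involve orders, is due to Andersen \cite{And}.

We make no assumption on $\phi$ or on its action on homology. We work at odd levels $N\ge3$ and lift $\rho_N(\phi)$ to a matrix whose determinant is a root of unity. Let $T_\phi(N)$ be the largest modulus of a Galois conjugate of $\tr\rho_N(\phi)$. This trace is the quantum invariant of the mapping torus. \emph{Almost all} means outside a set of natural density zero.

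\begin{thm*}
Let $\phi\in\Gamma_g$ have a pseudo-Anosov piece.
\begin{enumerate}
\item[(i)] For almost all odd $N$, either $\tr\rho_N(\phi)=0$ or $\rho_N(\phi)$ has infinite order.
\item[(ii)] There are $c>0$ and an arithmetic progression of odd integers, for almost all terms $N$ of which $T_\phi(N)\ge e^{cN}$.
\item[(iii)] Every arithmetic progression of odd integers contains a progression $\mathcal P$ with the following property. For some $c>0$ and almost all $N\in\mathcal P$, a Galois conjugate of $\rho_N(\phi)$ has an eigenvalue of modulus at least $e^{cN}$.
\end{enumerate}
\end{thm*}

\begin{cor*}
For $\phi\in\Gamma_g$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\phi$ has a pseudo-Anosov piece;
\item[(b)] $\rho_N(\phi)$ has infinite order for a set of odd $N$ of positive lower density;
\item[(c)] $\limsup_N\frac1N\log T_\phi(N)>0$.
\end{enumerate}
In (b) one may replace $\rho_N$ by the $SU(2)$ representation $\rho_{2N}$ studied in \cite{MN}.
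\end{cor*}

\begin{proof}
If $\rho_N(\phi)$ has finite projective order, its eigenvalues are roots of unity, and so $T_\phi(N)\le N^{3g-3}$. Hence (ii) shows that (a) implies (b) and (c). If (a) fails, a power of $\phi$ is a multitwist. It has finite order at every level, so (b) and (c) fail. Finally, $\rho_N$ is a tensor factor of $\rho_{2N}$ \cite[Theorem 1.5]{BHMV}.
\end{proof}

\subsection{Plan of the proof of the theorem}

We regard the trace at the root $e^{2i\pi x}$ as a function $F(x)$ of the rational number $x$. In Section 2 we write it as a sum of products of quantum factorials.

Replacing factorials by double sine functions turns this sum into an integral. A residue formula pairs the two and gives
\[F(-1/x)=\sum_l Z_l(x)\,m_l(x),\]
where the $Z_l$ are integrals and the $m_l$ are variants of the sum $F(x)$. The main point, proved in Section 4, is that the $Z_l(x)$ are exponentially small as $x\to0^+$. Indeed, their phase is a generating function for the action of $\phi$ on Teichm\"uller space, and this action has no fixed point, even in an approximate sense. If the denominator of $-1/x$ is kept fixed and the left side is nonzero, some $m_l(x)$ must therefore be exponentially large.

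It remains to pass from the $m_l$ to $F$ itself, which is done in Section 3. All the functions $F\circ\gamma$, for $\gamma\in SL_2(\Z)$, lie in a space of finite dimension over meromorphic functions. A dimension count then lets us replace the $m_l(x)$ by finitely many values $F(\gamma_jx)$, which are traces at other levels. The same finiteness gives a linear recurrence in the level, from which the density statements follow.

\subsection{Remarks and perspectives}

The finiteness just mentioned is a form of Zagier's quantum modularity, in the matrix version of \cite{GZ,GW}. Relating sums at $x$ and $-1/x$ through an integral is an idea from \cite{GK}, applied by Wheeler \cite{Wh} to a closed hyperbolic manifold. We prove the version that we need. Our integrals are of the kind met in quantum Teichm\"uller theory, where exponential decay is predicted by Andersen and Kashaev \cite{AK}. The relation between $6j$-symbols and changes of Fenchel--Nielsen coordinates is also known \cite{NRS,TV}, and we check it directly for our formulas.

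We do not prove the whole conjecture of \cite{AMU}. The following questions remain.
\begin{itemize}
\item[-] Can the traces of all fixed powers of $\phi$ vanish on a set of levels of positive density? By (i), this is the only obstacle to the conjecture at almost all odd levels.
\item[-] Is the exceptional set in (i) finite?
\item[-] Can one take the root $e^{2i\pi/N}$, and identify the growth rate with the volume as predicted in \cite{CY}?
\end{itemize}

\section{Review of TQFT}

Throughout, $x=M/N$ is a fraction in lowest terms with $N>0$. We set
\[Q=e^{i\pi x},\qquad q=Q^2,\qquad\{n\}=2\sin(\pi nx),\]
\[\{n\}!=\prod_{i=1}^n\{i\},\qquad(q)_n=\prod_{i=1}^n(1-q^i)=(-i)^nQ^{n(n+1)/2}\{n\}!.\]
By convention, \emph{a product containing a factorial of $n$, in the numerator or the denominator, is zero unless $0\le n<N$}. We never cancel factorials.

\subsection{Bases and elementary steps}

Suppose for the moment that $M$ and $N\ge3$ are odd. Take the Kauffman variable $e^{i\pi x/2}$ and use only the even colors $2j$, calling $j$ the \emph{spin}. This gives $\rho_N$, and changing $M$ gives its Galois conjugates. A triple of spins is admissible when
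\[\Theta(a,b,c)=\frac{(-1)^{a+b+c}\{a+b+c+1\}!}{\{a+b-c\}!\{b+c-a\}!\{c+a-b\}!}\]
is nonzero.

View $\Sigma$ as the double of a disc $\Delta$ with $g$ holes, and call \emph{mirror} the involution exchanging the two copies. A \emph{spine} is a trivalent graph onto which $\Delta$ retracts by deformation. The meridians of its edges form a pants decomposition of $\Sigma$, and its admissible colorings index a basis of the TQFT space. We multiply the usual basis vector by $\{2j\}!$ for each edge and divide it by the denominator of $\Theta$ for each vertex.

Any two spines are related by flips, that is, Whitehead moves. Each Lickorish generator of $\Gamma_g$ is either the twist along a meridian of some spine, or the twist along a hole which some spine encircles by a loop. So $\rho_N(\phi)$ is a product of steps of three kinds: meridian twists, flips and loop twists. A meridian twist or its inverse multiplies by $q^{\pm j(j+1)}$. Here are the other two.

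\begin{lem}\label{flip}
Let a flip replace the vertices $(a,b,e),(c,d,e)$ by $(a,c,f),(b,d,f)$. Its coefficient from $e$ to $f$ is
\[\frac{\{2f+1\}\,R}{\Theta(a,c,f)\,\Theta(b,d,f)},\]
where, with $s'=s+c-b$,
\begin{multline*}
R=\frac{\{a+b+e+1\}!\,\{a+c+f+1\}!}{\{a+e-b\}!\{c+d-e\}!\{c+e-d\}!\{a+f-c\}!\{b+d-f\}!\{b+f-d\}!}\\
\times\sum_s\frac{(-1)^{s+c+d}\,\{s+c+d+1\}!\{s+c-d\}!\{s+a-b\}!}{\{a+b-s\}!\,\{s-e\}!\{s+e+1\}!\,\{s'-f\}!\{s'+f+1\}!}.
\end{multline*}
\end{lem}

\begin{proof}
By \cite{MV}, the formula holds with
\[R=\sum_z\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\prod_j\{S_j-z\}!},\]
where the $T_i$ are the sums of the four triples and the $S_j$ are $a+b+c+d$, $a+d+e+f$ and $b+c+e+f$. Put $z=a+b+c+d-n$. We get a terminating balanced ${}_4\phi_3$ whose parameters are the powers of $q$ with exponents
\[\begin{matrix}e-a-b,\quad f-a-c,\quad e-c-d,\quad f-b-d\,;\\ -(a+b+c+d+1),\quad e+f-b-c+1,\quad e+f-a-d+1.\end{matrix}\]
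Apply Sears' transformation \cite[(III.15)]{GR}, with denominators cleared, keeping the first two upper parameters and the first lower one. Setting $s=a+b-n$ gives the formula for generic $q$. It specializes because admissibility keeps the arguments in all denominators below $N$.
\end{proof}

\begin{lem}\label{loop}
Consider a loop attached to an edge of spin $c$. Put $\theta_b=\pi x(2b+1)$ and
\[P_a(\theta)=P_a(-\theta)=\sum_s\frac{\{a+s\}!\{a-s+c\}!}{\{a-s\}!\{a+s-c\}!}\,e^{i(2s-c)\theta}.\]
The coefficient of the loop twist, or of its inverse, from the spin $a$ to the spin $\bar a$ is
\[\frac1N\,\frac{\{2\bar a+1\}\{2\bar a-c\}!}{\{c\}!^2\{2\bar a+c+1\}!}\sum_b\frac{\{2b+1\}\{2b+c+1\}!}{\{2b-c\}!}\,q^{\pm b(b+1)}P_a(\theta_b)P_{\bar a}(\theta_b).\]
\end{lem}

\begin{proof}
Allow half-integers $a$ for a moment, and put $n=2a-c$. By the fusion rules, the boundary of the hole, colored by $1$, acts on the usual basis by
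\[u_n\mapsto u_{n+1}+\frac{\{n\}\{n+2c+1\}}{\{n+c\}\{n+c+1\}}\,u_{n-1}.\]
This is the recurrence of the monic continuous $q$-ultraspherical polynomials in $2\cos\theta$ with parameter $q^{c+1}$, which are $\{n\}!P_a/(\{c\}!\{2a\}!)$. Hence, for integer $a$, our normalized basis vector is identified with the function $b\mapsto P_a(\theta_b)$, up to a factor independent of $a$. Here $b$ is the spin of the hole, so the twist multiplies by $q^{b(b+1)}$.

Let $W(\theta)=2\sin\theta\prod_{j=-c}^c2\sin(\theta+\pi jx)$. By \cite[\S7.4]{GR}, the mean of $P_aP_{\bar a}W$ is
\[2\delta_{a\bar a}\frac{\{c\}!^2\{2a+c+1\}!}{\{2a-c\}!\{2a+1\}}.\]
This function is an even Laurent polynomial in $e^{2i\theta}$ of degree $a+\bar a+1<N$. Its mean is therefore $2/N$ times its sum over the admissible $\theta_b$. The formula follows by orthogonal expansion.
\end{proof}

\subsection{The trace function}

Fix a sequence of steps representing $\phi$, starting and ending at a spine without loops. By inserting flips followed by their inverses, we arrange that every edge of this spine is flipped. We read the sequence cyclically.

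The trace is then a sum over $k\in\Z^m$, whose coordinates are of three kinds:
\begin{itemize}
\item[-] an \emph{edge variable} for each edge, from its creation by a flip or a loop twist to its disappearance;
\item[-] a variable $b$ for each loop twist;
\item[-] \emph{inner variables}: one $s$ for each flip, and two, $s$ and $\bar s$, for each loop twist.
\end{itemize}
Our convention on factorials enforces admissibility.

Each variable $j$ of the first two kinds carries exactly one factor
\[\{2j+1\}=-i\sum_{\sigma_j=\pm1}\sigma_jQ^{\sigma_j}q^{\sigma_jj}.\]
We expand these factors, and in the term with sign $\sigma_b$ we write $P_a(\sigma_b\theta_b)P_{\bar a}(\sigma_b\theta_b)$. Set $\sigma_j=0$ for the inner variables. If $p_0$ is the number of loop twists, we obtain $N^{p_0}\tr\rho_N(\phi)=F(x)$, where
\begin{equation}\label{F}
F(x)=\sum_\sigma\Big(\prod_{\sigma_j\ne0}-i\sigma_jQ^{\sigma_j}\Big)\sum_{k\in\Z^m}v^\sigma_x(k)\,q^{\sigma\cdot k}
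\end{equation}
and each $v=v^\sigma$ has the form
\begin{equation}\label{term}
v_x(k)=q^{B(k)+B_1(k)}\prod_j(-1)^{c_jL_j(k)}\{L_j(k)+c_j\}!^{\epsilon_j}.
\end{equation}
Here the $L_j$ and $B_1$ are integral linear forms, $B$ is a quadratic form with integral symmetric matrix, $c_j\in\{0,1\}$ and $\epsilon_j=\pm1$. The exponent $B+B_1$ is the sum of the terms $\pm j(j+1)$ from the twists and the terms $\sigma_b(s+\bar s-c)(2b+1)$.

Two facts are read off from Lemmas \ref{flip} and \ref{loop}. First, the signs are those of \eqref{term}. For instance, the five forms in $R$ with $c_j=1$ add up to $s+c+d$ modulo $2$. Second, \emph{the $L_j$ can be grouped in pairs congruent modulo $2$}.

From now on, \eqref{F} defines $F(x)$ for every rational $x$. The functions $\sum_kv^\sigma_x(k)q^{n\cdot k}$, for $n\in\Z^m$, are called the \emph{moments}.

\section{Comparison of levels}

\subsection{Settings}

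For $x>0$, let $S(\zeta)$ be the double sine function with periods $1$ and $x$ (see \cite{TV,Ra}). It is meromorphic, with poles in $(-\infty,0]$ and zeros in $[1+x,\infty)$. It has modulus $1$ on the line $\re\zeta=(1+x)/2$, and
\[S(\zeta+x)=2\sin(\pi\zeta)S(\zeta),\qquad S(\zeta+1)=2\sin(\pi\zeta/x)S(\zeta),\qquad S(1)=x^{-1/2}.\]
It continues to complex $x$ near $\R_{>0}$. Locally uniformly in such $x$, as $\zeta/\sqrt x\to\pm i\infty$ in a vertical strip,
\begin{equation}\label{gauss}
S(\zeta)=\exp\big(\mp i\pi\zeta(\zeta-1-x)/2x+O(1)\big).
\end{equation}
A tilde on $q$ or on a factorial indicates that $x$ is replaced by $-1/x$.

\begin{lem}\label{lattice}
Let $x=M/N>0$, and let $n,\tilde n$ be integers with $\zeta=\tilde n+1-xn\in(0,1+x)$. Then $0\le n<N$ if and only if $0\le\tilde n<M$. In that case,
\[\sqrt x\,S(\zeta)\,\{n\}!=(-1)^{(n+1)\tilde n}\,\widetilde{\{\tilde n\}!}.\]
\end{lem}

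\begin{proof}
The first claim follows from $\tilde n-x<xn<\tilde n+1$. For the second, go from $1$ to $\tilde n+1$ by steps $1$, and then to $\zeta$ by steps $-x$.
\end{proof}

A \emph{contour} is a set $\mathcal C=\{\theta(y)+iy:y\in\R^m\}$, where $\theta:\R^m\to\R^m$ is smooth and bounded with bounded derivative. We shall integrate over contours exponentially decreasing products of the following factors: double sines of affine forms, Gaussians $e^{iH(u)/x}$ with $H$ real, exponentials, polynomials, and inverses of binomials in the $e^{2i\pi u_j}$. The contour will stay at positive distance from the poles of each factor.

\emph{Such an integral is analytic in $x$.} Indeed, for complex $x$ near $x_1>0$, use the contour $\theta(y)+i\sqrt{x/x_1}\,y$. No pole is crossed. By \eqref{gauss}, the logarithm of the bound on the integrand changes by $O(1+|x-x_1||y|)$, so convergence is uniform.

\subsection{A residue formula}

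Consider functions $\beta(u,k)$ on $\C^m\times\Z^m$ which are meromorphic in $u$ and vanish for all but finitely many $k$. Put
\[z_j=e^{2i\pi u_j},\quad w_j=q^{-k_j},\quad U_j=\frac{z_j}{w_j}-1,\quad D_j\beta(u,k)=\beta(u-xe_j,k+e_j).\]
The $D_j$ commute with multiplication by any function of $u+xk$, and in particular with the $U_i$. A \emph{$p$-chain} is a sum $\sum_J\beta_Je_J$ over subsets $J=\{j_1<\dots<j_p\}$ of $\{1,\dots,m\}$. We use the Koszul differential
\[\partial(\beta e_J)=\sum_l(-1)^{l-1}(D_{j_l}-1)\beta\,e_{J\setminus j_l}.\]

A \emph{ladder} is a sequence of $p$-chains $\beta_p$, for $0\le p\le m$, such that
\[\partial\beta_p=U_p\beta_{p-1}\quad\text{on }Y_{p-1}=\{U_1=\dots=U_{p-1}=0\}.\]
Ladders are produced as follows. Suppose that $U_1,\dots,U_m$ is a regular sequence on a complex, and that $\beta_p$ is a cycle modulo $U_1,\dots,U_p$. Write $\partial\beta_p\equiv U_p\beta_{p-1}$ modulo $U_1,\dots,U_{p-1}$. Applying $\partial$ and cancelling $U_p$, we see that $\beta_{p-1}$ is a cycle modulo $U_1,\dots,U_{p-1}$. So every $\beta_m$ which is a cycle modulo all the $U_j$ starts a ladder.

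For a contour $\mathcal C$, put $\mathcal C_J=\mathcal C-x[0,1]^J$.

\begin{lem}\label{residue}
Suppose that each component $\beta_J$ of a ladder is holomorphic and exponentially decreasing on the $\epsilon$-neighborhood of $\mathcal C_J$. Suppose that $\beta_m(\tilde k-xk,k)=G(\tilde k)$ for all $k,\tilde k\in\Z^m$ such that $\tilde k-xk$ lies in the $\epsilon$-neighborhood of $\mathcal C_{\{1,\dots,m\}}$. Then, with a sign depending only on $m$,
\[\sum_{\tilde k}G(\tilde k)=\pm\sum_k\int_{\mathcal C}\beta_0(u,k)\,du.\]
\end{lem}

\begin{proof}
Let $t=(\re u-\theta(\im u))/x\in\R^m$. Choose a smooth function $\psi$ on $\R$ of integral $1$, supported very near $0$, and put $\chi(t)=\int_t^{t+1}\psi$. With $\iota_j$ the formal contraction of $dt_j$, define forms on $\C^m$ by
\[\omega_J=\prod_{j\in J}\chi(t_j)\prod_{j\notin J}\psi(t_j)\ \iota_{j_1}\cdots\iota_{j_p}(dt_1\wedge\dots\wedge dt_m).\]
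The form $\omega_J$ is bounded and supported near $\mathcal C_J$, and
\[d\omega_J=\sum_l(-1)^{l-1}(D_{j_l}^{-1}-1)\,\omega_{J\setminus j_l}.\]
Put $I_p=\sum_{|J|=p}\int_{Y_p}\beta_J\,\omega_J\wedge du_{p+1}\cdots du_m$, where the integral includes the sum over $k$. Substitute $\beta_{p-1}=\partial(\beta_p/U_p)$ in $I_{p-1}$. The function $1/U_p$ is locally integrable and the $D_j$ preserve $Y_{p-1}$. A change of variables therefore gives
\[I_{p-1}=\sum_{|J|=p}\int_{Y_{p-1}}\frac{\beta_J}{U_p}\,d\omega_J\wedge du_p\cdots du_m.\]
All residues of $du_p/U_p$ equal $1/2i\pi$, so the Cauchy--Pompeiu formula gives $I_{p-1}=\pm I_p$.

Up to sign, $I_0$ is an average of integrals of $\sum_k\beta_0$ over small translates of $\mathcal C$, and these integrals are all equal. On the other hand, $Y_m$ consists of the points $(\tilde k-xk,k)$. Since $\sum_{n\in\Z}\chi(t-n)=1$, we have $I_m=\pm\sum G(\tilde k)$.
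\end{proof}

\subsection{Modularity of the trace function}

For $x_1\in\R$, consider germs of functions defined on the rationals of a punctured neighborhood of $x_1$. They form a vector space over the field of meromorphic germs at $x_1$.

\begin{prop}\label{modular}
There is a finite family of functions on $\mathbb Q$ whose spans $E_{x_1}$ have the following properties.
\begin{enumerate}
\item[(a)] Each $E_{x_1}$ contains all the moments, and hence $F$.
\item[(b)] The dimension $r$ of $E_{x_1}$ is constant. A basis at $x_1$ is a basis at all nearby points.
\item[(c)] If $\gamma\in SL_2(\Z)$ and $\gamma x_1\ne\infty$, composition with $\gamma$ is a bijection $E_{\gamma x_1}\to E_{x_1}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Reduction to a box.} Fix an integer $n$, an integral symmetric $n\times n$ matrix $H$ and exponents $\epsilon_j\in\{0,\pm1\}$. For $\alpha,\alpha'\in\Z^n$ and a polynomial $P$ of bounded degree, consider the \emph{box sum}
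\[\mu_{\alpha,\alpha',P}(x)=\sum_{k\in[0,N)^n}P(k)\,(-1)^{\alpha\cdot k}\,Q^{H(k)+\alpha'\cdot k}\prod_j(q)_{k_j}^{\epsilon_j}.\]
Every moment is a combination of functions $N^{-p}\mu$ over $\C[Q^{\pm1}]$, with $p$ bounded and one type $(H,\epsilon)$ for each $\sigma$.

To see this, use $a+b-s$ as inner variable for a flip, and $a-s$, $\bar a-\bar s$ for a loop twist. The support of $v$ then lies in $[0,N)^m$. Convert each $\{\cdot\}!$ to $(q)_{\cdot}$. Since the $L_j$ come in congruent pairs, the resulting sign and power of $Q$ have the required form. Now give each factorial its own variable $n_j\in[0,N)$, and put $\Delta_j=n_j-L_j(k)-c_j$. The condition $\Delta_j=0$ is imposed by the factor $\frac1N\sum_{l=0}^{N-1}q^{l\Delta_j}$, multiplied by a polynomial in the bounded quantity $\Delta_j/N$.

We let $E_{x_1}$ be the span of all these $N^{-p}\mu$.

\emph{Finite generation.} Functions of $(x,k)$, modulo those which vanish for all large $N$, form a module over the quantum torus generated over $\C(Q)$ by the $Q^{k_j}$ and the shifts. Each factor in a box sum is holonomic. For instance, $(q)_k^{\epsilon}$, extended by zero outside $[0,N)$, satisfies its usual recurrence multiplied by $1-q^{k+1}$.

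By Sabbah's theorems \cite{Sab} (see \cite[\S3]{GL}), products of holonomic elements are holonomic, and the coinvariants of a holonomic module under the shifts have finite dimension. Summation factors through these coinvariants. So finitely many box sums span the others over $\C(Q)$, each relation being valid for large $N$. The same finite family thus spans every $E_{x_1}$. In particular, $r(x_1)=\dim E_{x_1}$ is upper semicontinuous.

\emph{The inversion, for $0<x_1<1$.} Put
\[\Phi(u)=\sqrt x\,S(u+1)\,e^{-i\pi u(u+1-x)/2x}.\]
Then $\Phi(u-x)=\Phi(u)/(1-q/z)$. In the range of Lemma \ref{lattice} we have $\Phi(\tilde k-xk)(q)_k=(\tilde q)_{\tilde k}$. Let $p(z)=z^{-K}(1+z)^{2K}$, with $K$ to be chosen, and set
\[h_j=\frac{\Phi(u_j)^{\epsilon_j}}{p(z_j)}\,\nu_j(k_j),\qquad\nu_j(k)=p(q^{-k})\,(q)_k^{\epsilon_j}\,\mathbf 1_{0\le k<N}.\]
Under $u_j\mapsto u_j-x$, the first factor is multiplied by a quotient of polynomials $A(z_j)/A'(z_j)$. The zeros of $A'$ lie in $\{0,\pm q\}$. Including $z-q$ in both polynomials, we have $A(w)\nu_j(k+1)=A'(w)\nu_j(k)$ for all $k$. Hence $(D_j-1)h_j=U_jh'_j$, where, omitting indices,
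\[h'=\frac{\Phi(u)^\epsilon\,w}{p(z)A'(z)}\Big(\frac{A(z)-A(w)}{z-w}\,\nu(k+1)-\frac{A'(z)-A'(w)}{z-w}\,\nu(k)\Big).\]
This is a finite sum of products of a function of $u$ and a function of $k$. On the line $\re u=x/2$, the functions of $u$ are regular and $O(e^{(C-2\pi K)|\im u|})$, with $C$ independent of $K$.

Put $\hat u=u+xk$ and
\[G_0=P(\hat u)\exp\big(i\pi\big((\alpha-\alpha'/x)\cdot\hat u+xH(k)-H(u)/x\big)\big).\]
Then $D_jG_0=\kappa_jG_0$ with $\kappa_j=\prod_i(1+U_i)^{H_{ij}}$. For $h_I=G_0\prod_{j\in I}h'_j\prod_{j\notin I}h_j$ and $j\notin I$, this gives
\[(D_j-1)h_I=(\kappa_j-1)h_I+\kappa_jU_jh_{I\cup j}.\]
The symbols $h_Ie_J$ with $I\cap J=\emptyset$ therefore generate a complex of free modules over $\Z[(1+U_j)^{\pm1}]$. It depends only on $H$, and its differential vanishes modulo the $U_j$. So $h_\emptyset$ starts a ladder, with coefficients independent of $K$ and $x$.

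Take the contour $\re u_j=x/2$. Each $h_j$ is holomorphic near the strip $|\re u_j|\le x/2$, because $x<1$. For $K$ large, Lemma \ref{residue} applies. Its left side is $\mu_{\alpha,\alpha',P}(-1/x)$. Separating the variables in $\beta_0$, its right side is a combination of box sums of the same type at $x$, with coefficients analytic near $x_1$.

The denominator of $-1/x$ is $xN$. Hence composition with $-1/x$ maps $E_{-1/x_1}$ into $E_{x_1}$. The same holds for $-1<x_1<0$ by complex conjugation.

\emph{Conclusion.} The translation $x\mapsto x+1$ permutes the box sums. The set where $r(\cdot)$ is minimal is thus open and periodic, and it contains $-1/x$ whenever it contains $x$ with $0<|x|<1$. It contains a rational, hence $0$ by Euclid's algorithm, hence a half-line, hence $\R$. This proves (b). It also proves (c) for translations, and for the inversion at $x_1\ne0,\pm1$.

Next, (c) holds for $x\mapsto x/(1+x)$ at $0$, by the factorization
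\[x\mapsto x+2\mapsto\frac{-1}{x+2}\mapsto\frac{x+1}{x+2}\mapsto-\frac{x+2}{x+1}\mapsto\frac x{x+1}.\]
Up to translations, this map is the inversion at $1$, so the points $\pm1$ are covered. Finally, write any $\gamma$ as a word in translations and inversions. Each passage of $x_1$ through $\infty$ is a power of $x\mapsto x/(1+x)$ applied at $0$. This proves (c).
\end{proof}

\subsection{Proof of the theorem}

The hypothesis on $\phi$ enters only through the following statement, proved in Section 4.

\begin{prop}\label{decay}
Suppose that $\phi$ has a pseudo-Anosov piece. There are finitely many moments $m_l$, a constant $c>0$, and analytic functions $Z_l=O(e^{-c/x})$ on an interval $(0,x_0)$, such that
\[F(-1/x)=\sum_lZ_l(x)\,m_l(x)\qquad\text{for all rational }x\in(0,x_0).\]
\end{prop}

\begin{lem}\label{ineq}
Let $D$ be even. There are $c>0$ and at most $r$ matrices $\gamma_j\in SL_2(\Z)$, congruent to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo $D$ and with bottom rows $(c_j,d_j)$, $d_j>0$, such that for all small rational $x>0$,
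\[|F(-1/x)|\le e^{-c/x}\sum_j|F(\gamma_jx)|.\]
\end{lem}

\begin{proof}
Consider a non-horizontal ray in $\R^2$, spanned by $(t_1,t_2)$. Attach to it the subspace of $E_{t_1/t_2}$ spanned by the $F\circ\gamma$, where $\gamma$ lies in the given congruence class and sends the ray into the open upper half-plane.

By Proposition \ref{modular}, the dimension of this subspace is lower semicontinuous and invariant under the principal congruence subgroup $\Gamma(D)$. This group contains nontrivial unipotents fixing any given rational line, so all its orbits of rays are dense. The dimension is therefore a constant $d\le r$.

Choose a basis $F_j=F\circ\gamma_j$, $j\le d$, for the ray through $(0,1)$. Complete it to a basis $F_1,\dots,F_r$ of $E_0$. The coordinates of the $m_l$ in this basis are meromorphic at $0$. So Proposition \ref{decay} gives $F(-1/x)=\sum_jZ'_j(x)F_j(x)$ for small $x>0$, with $Z'_j$ analytic and exponentially small.

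At a small $x_1>0$, the $F_j$ are still a basis, and the first $d$ of them span the subspace attached to $(x_1,1)$. This subspace contains $F(-1/x)$. Hence $Z'_j=0$ for $j>d$.
\end{proof}

\begin{lem}\label{dichotomy}
Let $f(n)$ be a sequence whose translates span a space of germs at $+\infty$ of finite dimension over convergent Laurent series in $1/n$. Then there is $L$ such that, on each class modulo $L$, either $|f(n)|\le e^{o(n)}$, or $|f(n)|\ge e^{cn}$ for some $c>0$ and almost all $n$.
\end{lem}

\begin{proof}
Choose $L$ so that the span $V_L$ of the $f(n+jL)$, $j\in\Z$, has minimal dimension $d$. For every multiple $L'$ of $L$, we have $V_{L'}=V_L$, and the $f(n+jL')$ with $0\le j<d$ form a basis.

The vector $y(n)$ formed by a basis satisfies $y(n+L)=A(1/n)y(n)$, with $A$ invertible and meromorphic at $0$. The asymptotic theory of linear difference equations \cite{BT,PS} shows that, on each class modulo $L$, the quantity $\frac1n\log\|y(n)\|$ has a limit in $[-\infty,\infty]$. If the limit is at most $0$, we are in the first case.

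Otherwise let it exceed $2c>0$, and suppose that $|f(n)|<e^{cn}$ on a subset of the class of positive upper density. Apply Szemer\'edi's theorem in intervals of a fixed large length. The subset contains infinitely many progressions of length $d$ with the same difference $L'$. At their first terms, $\|y(n)\|\le n^Ce^{cn}$, which is a contradiction.
\end{proof}

Call a progression of odd integers \emph{good} if $T_\phi(N)\ge e^{cN}$ for some $c>0$ and almost all of its terms. Let $\mathcal U\subset\widehat\Z$ be the union of the closures of the good progressions. With the notation of Lemma \ref{ineq}, we claim:

\medskip\noindent$(*)$ \emph{If $M\ge3$ is odd, $T_\phi(M)\ne0$, and $n\in1+D\widehat\Z$ is prime to $M$, then $c_jM+d_jn\in\mathcal U$ for some $j$.}\medskip

Indeed, let $N\to\infty$ with $N\equiv n$ modulo $MD$, and put $x=M/N$. The number $F(-N/M)$ is constant and nonzero. The fraction $\gamma_jx$ has odd numerator and odd denominator $c_jM+d_jN$. The shift $N\mapsto N+MD$ is the map $x\mapsto x/(1+Dx)$, which preserves $E_0$. So Lemma \ref{dichotomy} applies to each sequence $F(\gamma_jx)$. Restrict $N$ to a sufficiently fine class containing $n$. By Lemma \ref{ineq}, the first alternative cannot hold there for all $j$. This proves $(*)$.

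\medskip\noindent\emph{Proof of (ii) and (iii).} The representation $\rho_3$ has dimension one, so $T_\phi(3)=1$ and $(*)$ gives (ii).

For (iii), take a progression $M+D\mathbb N$ with $M\ge3$ odd and $D$ even. Since $\rho_M(\phi)$ is invertible, some positive power has nonzero trace. Apply $(*)$ to the corresponding power of $\phi$. As $c_jM+d_jn\equiv M$ modulo $D$, we obtain a good progression inside the given one. The dimension grows polynomially, so an exponentially large trace forces an exponentially large eigenvalue.

\medskip\noindent\emph{Proof of (i).} It suffices to show that
\[\mathcal B=\{N\text{ odd}:\ 0<T_\phi(N)\le N^{3g-3}\}\]
has density zero. Suppose not. Then the measures $\frac1X\sum_{N\in\mathcal B,\,N\le X}\delta_N$ on $\widehat\Z$ have a nonzero limit point. It is bounded by Haar measure and vanishes on $\mathcal U$. So its density exceeds some $\delta>0$ on a set $\mathcal K$ of positive measure, disjoint from $\mathcal U$.

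Let $\epsilon>0$ be small. By the martingale convergence theorem, for every large $P$ there is a class $\mathcal R$ modulo $D=P!$ in which $\mathcal K$ has relative measure above $1-\epsilon$. Then $\mathcal B$ has relative upper density at least $\delta/2$ in $\mathcal R$. Take the $\gamma_j$ given by Lemma \ref{ineq} for this $D$.

If $(M,n)$ is uniform in $\mathcal R\times(1+D\widehat\Z)$, each $c_jM+d_jn$ is uniform in $\mathcal R$. So the periodic function
\[\pi_1(M)=\sum_j\operatorname{Prob}_n(c_jM+d_jn\notin\mathcal K)\]
has mean at most $r\epsilon$ on $\mathcal R$. The function $\pi_2(M)=\sum_{p\mid M,\,p>P}1/p$, where $p$ runs over primes, has upper mean at most $1/P$ on the positive integers of $\mathcal R$.

Choose $\epsilon$ and $P$ with $2r\epsilon+2/P<\delta/2$. By Markov's inequality, some $M\in\mathcal B\cap\mathcal R$ has $\pi_1(M)<1/2$ and $\pi_2(M)<1/2$. There is then an $n\in1+D\widehat\Z$, prime to $M$, with all $c_jM+d_jn$ in $\mathcal K$. This contradicts $(*)$.\qed

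\section{Geometric interpretation}

We now prove Proposition \ref{decay}. By \eqref{F}, it is enough to treat each $v=v^\sigma$ separately. From here on, $c_j$ again denotes the constants in \eqref{term}.

\subsection{The dual integral}

Put $\zeta_j=L_j(u)+c_j(1-x)+1$ and
\[v^*(u)=\exp\Big(-\frac{2i\pi}x\big(B(u)+(1-x)B_1(u)+\sigma\cdot u\big)\Big)\prod_j\big(\sqrt x\,S(\zeta_j)\big)^{\epsilon_j}.\]
If $u=\tilde k-xk$ and all $\zeta_j$ lie in $(0,1)$, then
\begin{equation}\label{dual}
v^*(u)\,v_x(k)=v_{-1/x}(\tilde k)\,\tilde q^{\,\sigma\cdot\tilde k}.
\end{equation}
For the exponential factor this is a direct expansion. For the factorials it is Lemma \ref{lattice}: a pair $L_i\equiv L_j$ modulo $2$ contributes the sign $(-1)^{(c_i+c_j)L_j(k+\tilde k)}$, as \eqref{term} requires.

To ensure convergence we use $p(z)=\prod_{j=1}^m\prod_{i=0}^{K-1}z_j^{-1}(1-q^iz_j)^2$. Call \emph{binomials} the expressions $1-q^iz^{L_j}$, $1-q^iz_j$ and $1-q^{K+i}z_j$, for $i\in\Z$.

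\begin{lem}\label{ladder}
There is a ladder with $\beta_m=v^*(u)v(k)p(w)/p(z)$ whose components are finite sums of terms
\[\alpha(z)\,\frac{v^*(u)}{p(z)}\,\nu(k).\]
Here $\alpha$ is a monomial divided by binomials, and $\nu$ is a translate of $v(k)p(w)$ multiplied by a Laurent polynomial in $Q$, $q^K$ and $w$. These expressions do not depend on $x$ or $K$.
\end{lem}

\begin{proof}
Let $\Bbbk=\C[Q^{\pm1},q^{\pm K}]$, with $Q$ and $q^K$ treated as indeterminates. Let $\mathcal A$ be $\Bbbk[z^{\pm1}]$ with the binomials inverted. Let $\mathcal V$ be the $\Bbbk[w^{\pm1}]$-module of functions of $(x,K,k)$ generated by the translates of $\nu_0=v(k)p(w)$.

Under $u\mapsto u-xe_j$, the function $v^*/p$ is multiplied by $A_j(z)/A'_j(z)$, where $A_j$ and $A'_j$ are products of monomials and binomials. No half-integral power of $z$ occurs, because the linear forms in \eqref{term} come in congruent pairs. The same computation with factorials gives
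\[A_j(w)\,\nu_0(k+e_j)=A'_j(w)\,\nu_0(k)\]
when $k$ and $k+e_j$ both lie in the support of $v$. If only one of them does, one of finitely many binomials vanishes at $w$. Multiplying $A_j$ and $A'_j$ by these binomials, we get the relation for all $k$.

Let $D_j$ act on $\mathcal A\otimes_\Bbbk\mathcal V$ as it acts on the functions $\alpha v^*\nu/p$. The relation says that $1\otimes\nu_0$ is invariant modulo the $U_j$. The $U_j$ form a regular sequence on $\mathcal V[z^{\pm1}]=\mathcal V[(z/w)^{\pm1}]$, and localization preserves this. So $1\otimes\nu_0$ starts a ladder.
\end{proof}

To estimate $v^*$, put
\[\Lambda(\zeta)=\int_{1/2}^{\re\zeta}\log|2\sin\pi(t+i\im\zeta)|\,dt.\]
For $x$ small, $|\re\zeta|\le2$, and $\zeta$ at distance at least $x$ from $(-\infty,0]\cup[1,\infty)$, we have
\begin{equation}\label{asympt}
\log|S(\zeta)|=\Lambda(\zeta)/x+O\big(|\im\zeta|+\log(1/x)\big).
\end{equation}
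Indeed, the functional equation gives $\log|S|=O(1+|\im\zeta|)$ on the lines $\re\zeta=\frac{1+x}2\pm x$. By \eqref{gauss} and the maximum principle, this also holds between them. From there the functional equation expresses $x\log|S|$ as a Riemann sum for $\Lambda$. The integrand has boundedly many intervals of monotonicity and is $O(|\im\zeta|+\log(1/x))$, which proves \eqref{asympt}.

Write $u=-(\frac12,\dots,\frac12)+\delta+iy/\pi$ with $\delta,y\in\R^m$, and define the \emph{potential}
\[\Psi(\delta,y)=\re\big(-2i\pi(B(u)+B_1(u)+\sigma\cdot u)\big)+\sum_j\epsilon_j\Lambda(L_j(u)+c_j+1).\]
\emph{The letters $a,b,\dots,s$ now denote the coordinates of $y$.}

At $\delta=0$, most of the arguments of $\Lambda$ have real part $\frac12$. The exceptions come from the factorials
\[\{s-e\}!^{-1},\ \{s+e+1\}!^{-1},\ \{s'-f\}!^{-1},\ \{s'+f+1\}!^{-1}\]
of a flip, and $\{a+s\}!$, $\{a-s\}!^{-1}$ of a polynomial $P_a$. For these, the real part is $0$ if $\epsilon_j=1$ and $1$ if $\epsilon_j=-1$. We call the corresponding forms $\lambda_j=\epsilon_jL_j$ the \emph{walls}.

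We have $-\Lambda(it/\pi)=\Lambda(1+it/\pi)=|t|/2$. For each variable $b$, the term $2\sigma_bb$ coming from $\sigma\cdot u$ cancels the contribution of $B+B_1$. Hence
\begin{equation}\label{plateau}
\Psi(0,y)=\sum_{\text{edge variables }e}\big(2\sigma_ee-\max(|e|,|s_e^+|)-\max(|e|,|s_e^-|)\big)\le0.
\end{equation}
Here $s_e^\pm$ is the quantity $s$, $s'$ or $\bar s$ paired with $e$ at its creation or its disappearance.

Put $\Ch t=2\cosh t$ and $\Sh t=|2\sinh t|$. For a linear form $L$ in $y$, put
\[\lc L=\log(\Ch L)\,dL,\qquad\ls L=\log(\Sh L)\,dL.\]
The gradient of $\Psi$ in $\delta$ at $\delta=0$ is the closed $1$-form
\begin{equation}\label{xi}
\xi(y)=2\,dB(y)+\sum_{\text{walls}}\ls{\lambda_j}+\sum_{\text{other }j}\epsilon_j\lc{L_j}.
\end{equation}

\subsection{Fenchel--Nielsen coordinates}

Attach to a vertex the form
\[\lc{a+b+c}-\lc{a+b-c}-\lc{b+c-a}-\lc{c+a-b}.\]
To the contribution of each step in \eqref{xi}, add half the forms of the vertices it creates, and subtract half the forms of those it destroys. The total is unchanged, since the sequence is cyclic. The contributions become the following.

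A twist on a variable $j$ gives $\pm4j\,dj$. A flip gives
\begin{equation}\label{xiA}
\xi^{\rm flip}=\sum_L\lc L-\sum_{L'}\ls{L'}-\frac12\sum_{L,L'}\lc{L-L'},
\end{equation}
where $L$ runs over $s-a-b$, $s+a-b$, $s+c+d$, $s+c-d$, and $L'$ over $s\pm e$, $s'\pm f$.

For a loop twist, rename $\sigma_bb$ as $b$. Its contribution splits into a \emph{half-step} from $a$ to $b$, a twist on $b$, and a half-step from $b$ to $\bar a$. The first half-step gives
\begin{multline}\label{xiS}
\xi^{\rm half}=\ls{a+s}-\ls{a-s}+\lc{a-s+c}-\lc{a+s-c}-\lc c+2\,d\big((2s-c)b\big)\\
+\tfrac12\big(\lc{2b+c}-\lc{2b-c}-\lc{2a+c}+\lc{2a-c}\big).
\end{multline}
The second gives the same form in $\bar a,\bar s$. These forms are invariant under a change of sign of $e$ or $f$ in \eqref{xiA}, and of $a$ in \eqref{xiS}. We may thus take these variables positive.

A flip or half-step with form $\xi$ defines a relation between points $(y,p)$ and $(y',p')$ by
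\begin{equation}\label{rel}
\xi_s=0,\qquad p_{\rm in}=-\xi_{\rm in},\qquad p'_{\rm out}=\xi_{\rm out},\qquad p'_j=p_j+\xi_j\ \text{ for the other edges}.
\end{equation}
Subscripts denote components of $\xi$. We restrict to $|s|<e$ and $|s'|<f$ for a flip, and to $|s|<a$ for a half-step. The other edge variables are nonzero, with fixed signs. Finally, put
\[\ell_j=4|y_j|,\qquad\tau_j=\operatorname{sign}(y_j)\,p_j.\]

All our pants curves are invariant under the mirror. We normalize the Fenchel--Nielsen twists so that the mirror acts by $\tau\mapsto-\tau$. This changes each usual twist by a fixed multiple of the length. By Wolpert's formula \cite{Wo}, the form $\sum d\ell_j\wedge d\tau_j$ does not depend on the decomposition.

\begin{lem}\label{FN}
The relation \eqref{rel} is the change of Fenchel--Nielsen coordinates between the two pants decompositions.
\end{lem}

\begin{proof}
We check that it is the graph of a map, that it gives the correct new length, and that it commutes with $\tau\mapsto-\tau$. This is enough. Indeed, the map is symplectic since $\xi$ is closed. So it differs from the true change of coordinates by a symplectic map preserving all lengths. Such a map translates $\tau$ by a function of $\ell$, and the symmetry forces this function to vanish.

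\emph{A flip.} Let $\Pi(s)=\prod_L\Ch L$. The equations \eqref{rel} contain
\begin{equation}\label{eqA}
\Ch2f=\Ch2s'+\frac{\Pi(s)}{\Ch2e-\Ch2s},\qquad\exp(-\tau_e)=\frac{\Sh(e-s)}{\Sh(e+s)}\sqrt{\frac{\Pi(-e)}{\Pi(e)}}.
\end{equation}
So $s\mapsto\tau_e$ is a diffeomorphism from $(-e,e)$ to $\R$, and $f$ is determined.

Since $\sum L=\sum L'$, the expression for $\Ch2f$ is a rational function of $\exp(2s)$ which is regular at $0$ and $\infty$. Its only poles are simple, at $s=\pm e$. Compare polar parts, and evaluate at $s=a+b+i\pi/2$ to find the constant term. With $t_j=\Ch2j$, the result is
\[t_f(t_e^2-4)=2(t_at_c+t_bt_d)+t_e(t_at_d+t_bt_c)+\Ch(\tau_e)\sqrt{\Pi(e)\Pi(-e)}.\]
Here $\Pi(e)\Pi(-e)$ is the product of $t_a^2+t_b^2+t_e^2+t_at_bt_e-4$ and the same expression in $c,d,e$. This is the length formula for the four-holed sphere \cite{Ok}.

Let $s_1,s_2$ correspond to $\pm\tau_e\ne0$. They give the same $f$. As a function of $s$,
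\[\prod_L2\cosh L-\prod_{L'}2\sinh L'=4\kappa\sinh(s-s_1)\sinh(s-s_2)\]
for a constant $\kappa$, because the extreme terms cancel. Evaluating at a zero of $\cosh L$, or of $\sinh L'$, gives
\[|\kappa|\prod_{i=1,2}\Ch L(s_i)=\prod_{L'}\Ch(L-L'),\qquad|\kappa|\prod_{i=1,2}\Sh L'(s_i)=\prod_L\Ch(L-L').\]
Substituting in \eqref{xiA} and using $\sum dL=\sum dL'$, we find $\xi(s_1)+\xi(s_2)=0$. This is the required symmetry.

\emph{A half-step from $a$ to $b$.} Now the equations are
\begin{equation}\label{eqS}
e^{4b}=\frac{\Ch(a-s+c)\Ch(a+s-c)}{\Sh(a+s)\Sh(a-s)},
\end{equation}
\[e^{-\tau_a}=\frac{\Sh(a+s)\Ch(a-s+c)\Ch(2a-c)}{\Sh(a-s)\Ch(a+s-c)\Ch(2a+c)}.\]
The first ratio exceeds $1$, and $s\mapsto\tau_a$ is again a diffeomorphism onto $\R$. The sum of the numerator and denominator of the second fraction is $\Sh2a$ times the corresponding sum for the first. To see this, note that both sums are combinations of $1$ and $e^{\pm2s}$, and compare them at $s=\pm a$ and $s=a+c+i\pi/2$. It follows that
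\[\Ch2b=\Ch(\tau_a/2)\,\frac{\sqrt{\Ch(2a+c)\Ch(2a-c)}}{\Sh2a}.\]
This is the length formula for the one-holed torus \cite{Ok}.

Equation \eqref{eqS} reads $e^{4b}(\Ch2a-\Ch2s)=\Ch2a+\Ch(2s-2c)$. Factoring it as above, we find that its two roots satisfy
\[e^{2(s_1+s_2)}=e^{2c}\,\frac{\Ch(2b-c)}{\Ch(2b+c)},\]
\[\prod_{i=1,2}\Ch(a-s_i+c)\Ch(a+s_i-c)=e^{4b}(\Ch c)^2\,\frac{\Ch(2a+c)\Ch(2a-c)}{\Ch(2b+c)\Ch(2b-c)}.\]
By \eqref{xiS}, these identities say that $\xi_b$ and $\xi_c$ take opposite values at $s_1$ and $s_2$.

The half-step from $b$ to $\bar a$ is the inverse relation conjugated by $\tau\mapsto-\tau$. It is therefore the inverse change of coordinates.
\end{proof}

A twist gives $\tau\mapsto\tau\pm\ell$, which is the action of the Dehn twist. So the whole sequence of steps acts on Teichm\"uller space as a mapping class $\psi$. Depending on orientation conventions, $\psi$ is $\phi$ or its conjugate by the mirror. In both cases it has a pseudo-Anosov piece.

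\subsection{Absence of critical points}

We need to exclude approximate critical points, including at infinity and near the walls. Consider sequences $X=(X_n)$ in Teichm\"uller space. Passing to subsequences, we assume that the length of each simple closed curve either is bounded below or tends to $0$. In the second case the curve is \emph{pinched}. Pinched curves are disjoint, by the collar lemma.

Write $X\approx X'$ if the two sequences have the same pinched curves, and $\ell_{X_n}(\gamma)-\ell_{X'_n}(\gamma)\to0$ for every simple closed curve $\gamma$ crossing none of them. This is a $\Gamma_g$-invariant equivalence relation.

\begin{lem}\label{close}
Suppose that, in some Fenchel--Nielsen coordinates, $\ell_j-\ell'_j\to0$ for all $j$, and $\tau_j-\tau'_j\to0$ unless $\ell_j\to0$. Then $X\approx X'$.
\end{lem}

\begin{proof}
It suffices to compare the lengths of a curve $\gamma$ which crosses some pants curves, none of them pinched. A lift of $\gamma$ crosses a periodic sequence of lifts of pants curves. Thus $\Ch(\ell(\gamma)/2)$ is the trace of a product of matrices
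\[\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}\begin{pmatrix}\cosh(d/2)&\sinh(d/2)\\\sinh(d/2)&\cosh(d/2)\end{pmatrix},\]
where $d$ is the length of a common perpendicular and $t$ is the signed distance between two consecutive feet.

Take a pair of pants with boundary lengths $4a,4b,4c$. The perpendicular from the first boundary to the second has
\[\cosh d\pm1=\frac{\cosh2c+\cosh(2a\pm2b)}{\sinh2a\,\sinh2b}.\]
The perpendicular from the first boundary to itself has
\[\sinh^2\frac d2=\frac{\cosh^22b+\cosh^22c+2\cosh2a\cosh2b\cosh2c}{\sinh^22a}.\]
Its feet are at distance $h$ from the foot of the former perpendicular, where
\[e^{2h}=\frac{\cosh2c+e^{2a}\cosh2b}{\cosh2c+e^{-2a}\cosh2b}.\]
Each $t$ is a fixed linear combination of twists, lengths and such $h$.

So the logarithms of the matrix entries are Lipschitz functions of $(\ell,\tau)$, as long as the crossed curves have lengths bounded below. They do not involve the other twists. All entries are positive, so the logarithm of the trace has the same properties.
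\end{proof}

Let $\varrho=(\varrho_j)$ be positive numbers indexed by the walls. Let $\xi(y,\varrho)$ be the covector \eqref{xi} with $\Sh\lambda_j(y)$ replaced by $\varrho_j$. Say that $\varrho$ is \emph{$\epsilon$-adapted to $y$} if
\[\big|\log(1+\varrho_j)-\log(1+\Sh\lambda_j(y))\big|\le\epsilon\quad\text{for all }j.\]

\begin{prop}\label{nocrit}
There is $\epsilon>0$ such that $\|\xi(y,\varrho)\|\ge\epsilon$ whenever $\Psi(0,y)\ge-\epsilon$ and $\varrho$ is $\epsilon$-adapted to $y$.
\end{prop}

\begin{proof}
Otherwise, take a sequence of counterexamples with $\epsilon\to0$. We pass to subsequences freely. By \eqref{plateau}, $\sigma_ee\ge|s_e^\pm|-o(1)$ for each edge variable. Since $\xi(y,\varrho)$ is Lipschitz in $y$ for fixed $\varrho$, we may assume that $\sigma_ee>0$.

\emph{Each step is close to an exact solution.} Consider a flip, with $e,f>0$. Let $\varrho_\pm$ and $\varrho'_\pm$ be the numbers replacing $\Sh(e\pm s)$ and $\Sh(f\pm s')$. Define $|\hat s|<\hat e$ by $\Sh(\hat e\pm\hat s)=\varrho_\pm$. Then $\hat e-e$ and $\hat s-s$ tend to $0$.

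Define $\hat f$ by \eqref{eqA}, and put $\hat\varrho'_\pm=\Sh(\hat f\pm\hat s')$. As $\xi_s\to0$, we have
\[\Ch2\hat f-\Ch2\hat s'=\hat\varrho'_+\hat\varrho'_-=(1+o(1))\,\varrho'_+\varrho'_-.\]
Also $\varrho'_+\varrho'_-=\Ch(2f+o(1))-\Ch(2s'+o(1))$. Hence $\Ch2\hat f/\Ch2f\to1$, and so $\hat f-f\to0$.

Only the component $\xi_f$ depends on $\varrho'_\pm$ otherwise than through their product. If $f$ is bounded below, so is the larger of $\varrho'_\pm$. Its ratio to the corresponding $\hat\varrho'$ then tends to $1$, and therefore so does the other ratio. Thus every component of $\xi^{\rm flip}$ is within $o(1)$ of its value at the exact solution, except possibly $\xi_f$ when $f\to0$.

For a half-step, define $\hat a,\hat s$ from $\varrho_\pm$ in the same way, and $\hat b>0$ by \eqref{eqS}. Then $\xi_s\to0$ gives $\hat b-b\to0$, and all components change by $o(1)$. In particular we may assume that $b>0$.

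\emph{An approximate fixed point.} Between two consecutive steps, give each variable present the momentum $p_j$ obtained by adding the contributions to $\xi_j(y,\varrho)$ of all steps since its creation, the creation included. Together with the lengths $4|y_j|$, this defines a sequence in Teichm\"uller space. At a twist, this sequence is moved by the Dehn twist.

When a variable disappears, the condition $\xi_j\to0$ is the equation $p_{\rm in}=-\xi_{\rm in}$ up to $o(1)$. So, by Lemmas \ref{FN} and \ref{close} and the preceding paragraphs, the sequences before and after a flip or half-step are equivalent. Going once around the cycle, we obtain $\psi X\approx X$.

\emph{The contradiction.} Replace $\psi$ by a power which is pseudo-Anosov on a subsurface $\Sigma'$. The pinched curves form an invariant multicurve, so they cross no curve of $\Sigma'$. Hence, for every curve $\gamma\subset\Sigma'$ and every $i\in\Z$,
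\[\ell_{X_n}(\psi^i\gamma)-\ell_{X_n}(\gamma)\to0.\]
By Thurston's compactness theorem \cite{FLP}, or its version in shear coordinates when $\Sigma'$ has boundary \cite{FG}, there are two cases along a subsequence.

In the first, the hyperbolic structures on $\Sigma'$ converge, some boundaries possibly becoming cusps. The limit has infinitely many simple geodesics $\psi^i\gamma$ of the same length, which is impossible.

In the second, the lengths divided by constants tending to infinity converge to the intersection numbers with a nonzero measured lamination $\mu$ of $\Sigma'$. Its leaves may run to the boundary, but none is peripheral. The intersection of $\mu$ with $\psi^i\gamma$ is independent of $i$. Divide by the $|i|$-th power of the stretch factor and let $i\to\pm\infty$. We find that $\mu$ has zero intersection with both invariant laminations of $\psi$. This is impossible, since they fill $\Sigma'$.
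\end{proof}

\subsection{Proof of Proposition \ref{decay}}

Let $\epsilon$ be given by Proposition \ref{nocrit}. If $\Psi(0,y)\ge-\epsilon$, the covectors $\xi(y,\varrho)$ with $\varrho$ $\epsilon$-adapted form a convex set at distance at least $\epsilon$ from $0$. So there is a unit vector $n(y)$ on which they are all at most $-\epsilon$. If moreover $\log(1+\Sh\lambda_j(y))\le\epsilon$, then $\varrho_j$ may tend to $0$, and this forces $\lambda_j(n(y))\ge0$. If $\Psi(0,y)<-\epsilon$, put $n(y)=0$.

Away from $\delta=0$, the gradient $\nabla_\delta\Psi(\delta,y)$ is obtained from \eqref{xi} by replacing $L(y)$ with $L(y)-i\pi L(\delta)$ inside $|2\cosh|$ and $|2\sinh|$. Hence there is a small $\eta>0$ such that the following hold whenever $\|y-y'\|\le\eta$ and $\|\delta\|\le\eta$:
\begin{itemize}
\item[-] where it is defined, $\nabla_\delta\Psi(\delta,y)$ is within $\epsilon/2$ of some $\xi(y',\varrho)$ with $\varrho$ $\epsilon$-adapted to $y'$;
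\item[-] $|\Psi(0,y)-\Psi(0,y')|\le\epsilon/2$;
\item[-] if $|\lambda_j(y)|\le\eta$, then $\log(1+\Sh\lambda_j(y'))\le\epsilon$.
\end{itemize}
Take a smooth partition of unity $(\chi_\alpha)$, periodic under a fine lattice and subordinate to balls $B(y_\alpha,\eta)$. Put
\[\delta_0(y)=\eta\sum_\alpha\chi_\alpha(y)\,n(y_\alpha).\]
Integrate the gradient from $0$ to $\delta_0(y)$, first for $y$ off the walls and then by continuity. This gives
\[\Psi(\delta_0(y),y)\le\Psi(0,y)-\frac{\epsilon\eta}2\sum_{n(y_\alpha)\ne0}\chi_\alpha(y).\]
Either the last sum is $1$, or $\Psi(0,y)\le-\epsilon/2$. By \eqref{plateau}, it follows that
\begin{equation}\label{gain}
\Psi(\delta_0(y),y)\le-\epsilon\eta/2\qquad\text{for all }y.
\end{equation}
Moreover, $\lambda_j(\delta_0(y))\ge0$ whenever $|\lambda_j(y)|\le\eta$.

Let $\delta_1$ have coordinate $-1$ on the inner variables of flips, $1$ on those of loop twists, and $0$ elsewhere. Then $\lambda_j(\delta_1)=1$ for every wall. Let $\mathcal C$ be the contour given by $\delta=\delta_0(y)+K'x\,\delta_1$, where the constant $K'$ is large compared with the $L_j$ and with the exponents $i$ occurring in Lemma \ref{ladder}.

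For fixed $K$ and small $x$, consider the $x$-neighborhood of $\mathcal C_{\{1,\dots,m\}}$. There, each $\zeta_j$ is at distance at least $x$ from $(-\infty,0]\cup[1,\infty)$. Each binomial of the ladder has modulus at least a constant times $x$. Since $\re u_j$ is near $-\frac12$, we also have $|p(z)|\ge c_Ke^{2K\|y\|}$ with $c_K>0$.

A displacement of size $O(x)$ changes $\Psi/x$ by $O(\|y\|+\log(1/x))$. So \eqref{asympt} and \eqref{gain} give, for each $\alpha$ in Lemma \ref{ladder},
\[\Big|\alpha(z)\frac{v^*(u)}{p(z)}\Big|\le C_K\,x^{-C}\,e^{-\epsilon\eta/2x}\,e^{(C-2K)\|y\|},\]
with $C$ independent of $K$. Fix $K>C$.

Lemma \ref{residue} now applies. At the real points of the neighborhood, all $\zeta_j$ lie in $(0,1)$, so \eqref{dual} holds there. We obtain
\[\sum_{\tilde k}v_{-1/x}(\tilde k)\,\tilde q^{\,\sigma\cdot\tilde k}=\pm\sum_l\Big(\int_{\mathcal C}\alpha_l(z)\frac{v^*(u)}{p(z)}\,du\Big)\sum_k\nu_l(k).\]
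The integrals are analytic in $x$ and $O(e^{-\epsilon\eta/3x})$. As $K$ is fixed, each $\sum_k\nu_l(k)$ is a fixed combination of moments over $\C[Q^{\pm1}]$. Multiplying by the coefficients of \eqref{F} at $-1/x$, which are analytic and of modulus $1$, and summing over $\sigma$ proves the proposition.\qed

\end{document}
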